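\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{tikz}
\usepackage{hyperref}
\tikzset{int/.style={circle,draw,fill,inner sep=1.4pt}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GC}{\mathrm{GC}}
\newcommand{\HGC}{\mathrm{HGC}}
\newcommand{\G}{\mathsf{G}}
\newcommand{\Low}{\mathsf{Low}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Eu}{\mathsf{Eu}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\FS}{\mathcal{FS}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\ori}{\mathrm{or}}
\newcommand{\St}{\mathrm{St}}

\begin{document}
\title{Graph homology is carried by vertices of valence three and four}
\author{Claude}
\date{Autonomous unpublished manuscript}

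\begin{abstract}
We prove Merkulov's low-valence conjecture: every homology class of Kontsevich's commutative graph complexes is represented by graphs with only 3- and 4-valent vertices. More precisely, such graphs support a quasi-isomorphic subcomplex, also in the presence of hairs and twisted coefficients. The proof uses spectral sequences obtained by deleting a vertex or an Eulerian subgraph and treating the severed edges as hairs. The first of them also shows that the simplicial boundary of Outer space in rank $g$ is homotopy equivalent to a wedge of $(2g-3)$-spheres.
\end{abstract}

\maketitle

\section{Introduction}

Kontsevich's graph complexes $\GC_d$ take a few lines to define, but little is known about the shape of their cohomology classes. A natural first question is which graphs are needed to write these classes down.

We work with the dual complexes. They are spanned by connected graphs with vertices of valence at least three, and the differential $\partial$ contracts edges. For even $d$ the best known cycles are the odd wheels,
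\[
\begin{tikzpicture}[scale=.7,baseline=-.65ex]
\node[int] (c) at (0,0) {};
\foreach \i in {0,1,2} {\node[int] at (90+120*\i:1) {}; \draw (c)--(90+120*\i:1)--(210+120*\i:1);}
\end{tikzpicture}\,,\qquad
\begin{tikzpicture}[scale=.7,baseline=-.65ex]
\node[int] (c) at (0,0) {};
\foreach \i in {0,...,4} {\node[int] at (90+72*\i:1) {}; \draw (c)--(90+72*\i:1)--(162+72*\i:1);}
\end{tikzpicture}\,,\qquad \dots
\]
whose hubs have unbounded valence. A conjecture of S. Merkulov, see \cite{BW} and \cite[Conjecture 1.1]{And}, predicts that large valences can always be avoided.

\smallskip

{\bf Open Problem:} Show that every graph homology class has a representative in which all vertices have valence 3 or 4.

\smallskip

Let us recall what is known. Brun and Willwacher checked the conjecture by computer up to loop order 10 \cite{BW}, and Andersson recently proved it for the wheel classes \cite{And}. A graph of loop order $g$ with vertices of valence at most 4 has at least $2g-2$ edges. The conjecture is thus in line with the vanishing of graph homology in low degrees, known from \cite{grt} and, by way of the moduli space of curves, from \cite{CGP}. The bound 4 cannot be lowered, since for $g\geq 5$ the wheels have fewer edges than a trivalent graph.

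We prove the conjecture in a stronger form. Let $\G=\G_{g,S}(V)$ be the complex of graphs of loop order $g$, with hairs labelled by a finite set $S$, and with coefficients in a representation $V$ in characteristic zero; see section \ref{sec:graphs}. For $S=\emptyset$ this is any representation of $\Out(F_g)$, and the trivial and determinant representations give the duals of Kontsevich's complexes. Call an element of $\G$ \emph{low-valent} if it is a linear combination of graphs with only 3- and 4-valent vertices, hairs counting towards the valence. Define the subcomplex
\[
\Low=\{x\in \G \mid x \text{ and } \partial x \text{ are low-valent}\}.
\]

\begin{thm}\label{thm:main}
Let $2g-2+|S|>0$ and let $V$ be arbitrary. Write $\partial=\partial_0+\partial_1$, where $\partial_1$ contracts the edges whose two endpoints both have odd valence.
\begin{enumerate}
\item If $S\neq\emptyset$, then $H(\G,\partial_0)=\Low$.
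\item For every $S$, including $S=\emptyset$, the inclusion $\Low\subset (\G,\partial)$ is a quasi-isomorphism.
\end{enumerate}
In particular, Merkulov's conjecture holds for all $d$ and in all loop orders.
\end{thm}

Dually, $\GC_d$ is quasi-isomorphic to its quotient by the graphs having a vertex of valence at least 5 and their coboundaries. The same holds for the hairy graph complexes $\HGC_{m,n}$.

The proof needs a vanishing theorem with arbitrary coefficients, which answers a second open question. Let $\FS_g$ be the free splitting complex of $F_g$. The complement of Outer space in it is the \emph{simplicial boundary} $\partial\FS_g$. Br\"uck and Gupta showed that $\partial \FS_g$ is $(g-2)$-connected and homotopy equivalent to the complex of free factor systems, of dimension $2g-3$ \cite{BG}. The analogue for $\Out(F_g)$ of Rognes' connectivity conjecture \cite{Rog} asks that it be spherical. See \cite{Br} for recent work on this question and its relation to graph complexes.

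\begin{thm}\label{thm:sphere}
For $g\geq 2$, the simplicial boundary $\partial\FS_g$, and hence the complex of free factor systems of $F_g$, is homotopy equivalent to a wedge of spheres of dimension $2g-3$.
\end{thm}

Two related results, which we do not use, concern other complexes: the common basis complex of a free group \cite{BMP}, and the complex of non-simple disc systems of a handlebody \cite{PW}.

\medskip

{\bf Deleting a subgraph.} Our method comes from Khoroshkin, Willwacher and \v Zivkovi\'c \cite{KWZ}. They delete a distinguished vertex from a graph and regard the edges that ended there as hairs. The original differential becomes a deformation of the hairy one, and the deformed complex has known cohomology. The spectral sequence for the number of hairs then constrains the unknown hairy graph cohomology.

We use this idea twice, for graphs marked by a homotopy equivalence. First we delete a vertex, as in \cite{KWZ}. The loop order drops, and induction gives Theorem \ref{thm:sphere}. Second, we fix a mod 2 cycle $\gamma$ and cut out the part of its support that is attached to the hairs. This time the target of the spectral sequence is under control by the first step, and all terms of the first page but one are under control by induction. The remaining term is the complex of Eulerian graphs, whose homology is thereby forced into the 4-valent part. Finally, we turn an arbitrary graph into an Eulerian one by adding a hair at each vertex of odd valence.

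\subsection*{Structure of the paper}
Section \ref{sec:background} fixes notation and collects standard facts. The two deletion arguments occupy sections \ref{sec:vertex} and \ref{sec:euler}, and the former contains the proof of Theorem \ref{thm:sphere}. Theorem \ref{thm:main} is proved in section \ref{sec:odd}.

\section{Background and definitions}\label{sec:background}

\subsection{Basic notation}
Let $\K$ be a field of characteristic zero. Our complexes are homologically graded and vanish in negative degrees, and $\Sigma$ raises degrees by one. We write
\[
C\geq a \qquad\text{if } H_j(C)=0 \text{ for all } j<a.
\]
The following standard rules will be used throughout.
\begin{itemize}
\item If $C$ has a finite filtration whose graded pieces are $\geq a$, then $C\geq a$.
\item If $C'\subset C$, $C\geq a$ and $C/C'\geq a+1$, then $C'\geq a$.
\item If $C\geq a$ and $C'\geq a'$ are complexes of free abelian groups, then $C\otimes C'\geq a+a'$.
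\item If $C\geq a$ is a complex of projective modules over a ring $B$, then $C\otimes_B V\geq a$ for every module $V$.
\end{itemize}

\subsection{Marked graphs and graph complexes}\label{sec:graphs}
A graph of \emph{type} $(g,S)$ is a finite connected graph of loop order $g$ with hairs labelled by $S$. Tadpoles and multiple edges are allowed. Hairs count towards the valence $\val(v)$, but they are not edges, and their free ends are not vertices. A graph is \emph{stable} if all valences are at least 3. A type is stable if $2g-2+|S|>0$.

Fix a model graph of each stable type. A \emph{marking} of a graph $\Gamma$ is a homotopy class of homotopy equivalences from the model to $\Gamma$, relative to the free ends of the hairs. The markings of the model itself form a group $\A_{g,S}$, for example $\A_{g,\emptyset}=\Out(F_g)$. This group acts simply transitively on the markings of any $\Gamma$. A marked stable graph has no non-trivial automorphisms.

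Let $\X_{g,S}$ be the free abelian group on the isomorphism classes of marked stable graphs, each oriented by an ordering of its edges up to sign. The degree is the number of edges. The differential $\partial$ is the alternating sum of the contractions of the edges that are not tadpoles.

For a $\K[\A_{g,S}]$-module $V$ and any graph $\Gamma$ of type $(g,S)$, put $V(\Gamma)=\K[\text{markings of }\Gamma]\otimes_{\A_{g,S}}V$. Let $\ori(\Gamma)$ be the top exterior power of the span of the edges. We define
\[
\G_{g,S}(V)=\X_{g,S}\otimes_{\A_{g,S}}V=\bigoplus_{\Gamma\text{ stable}}\big(\ori(\Gamma)\otimes V(\Gamma)\big)_{\Aut(\Gamma)}.
\]
Since the groups $\Aut(\Gamma)$ are finite, $\K\otimes\X_{g,S}$ consists of projective $\K[\A_{g,S}]$-modules. The same is true of any invariant subcomplex spanned by marked graphs.

Up to a degree shift, the $g$-loop part of $\GC_d$ is dual to $\G_{g,\emptyset}(V)$, where $V=\K$ for even $d$ and $V=\Lambda^gH_1(F_g;\K)$ for odd $d$; cf.\ \cite{CV}. It does not matter for Theorem \ref{thm:main} whether tadpoles are admitted in $\GC_d$. For odd $d$, graphs with tadpoles are zero. For even $d$, graphs with multiple edges are zero, so the graphs with and without tadpoles span complementary subcomplexes. The duals of the hairy complexes $\HGC_{m,n}$ arise, apart from the graph without vertices, by (anti)symmetrizing over the labels in $S$. This is an exact operation and commutes with the formation of $\Low$.

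\subsection{Sphere systems}\label{sec:spheres}
To cut marked graphs into pieces we use Hatcher's model \cite{Hat}, see also \cite{HV}. Let $M_{g,S}$ be the connected sum of $g$ copies of $S^1\times S^2$, with open balls indexed by $S$ removed. A \emph{sphere system} is an isotopy class of a possibly empty family of disjoint, pairwise non-parallel spheres, none bounding a ball or parallel to the boundary. The systems are the simplices of the sphere complex. A system is \emph{simple} if all pieces obtained by cutting along it are simply connected. We use the following standard facts.
\begin{enumerate}
\item[(S1)] Passing to the dual graph identifies simple systems with marked stable graphs. Contracting an edge corresponds to omitting its sphere.
\item[(S2)] The pieces of a system $\rho$ are manifolds $M_{g',S'}$ of stable type. The systems containing $\rho$ correspond bijectively to tuples of systems in these pieces.
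\item[(S3)] Spheres in $M_{0,S}$ correspond to partitions of $S$ into two parts of size at least 2. Spheres can be made disjoint if and only if their partitions are nested. The sphere complex of $M_{0,S}$ is a wedge of $(|S|-4)$-spheres \cite{RW}, so that
\begin{equation}\label{equ:trees}
\X_{0,S}\geq |S|-3.
\end{equation}
\item[(S4)] For $g\geq 2$ the sphere complex of $M_{g,\emptyset}$ is $\FS_g$, and it is contractible. The non-simple systems form the subcomplex $\partial\FS_g$.
\end{enumerate}

\subsection{Eulerian graphs}\label{sec:eulerdef}
Let $\gamma\in H_1(M_{g,S},\partial M_{g,S};\Z/2)$. We call a sphere, or the dual edge or hair, \emph{odd} or \emph{even} according to its intersection number with $\gamma$. In a marked graph, $\gamma$ is a mod 2 cycle relative to the free ends, and the odd edges and hairs form its support. The number of odd hairs is even. The class $\gamma$ restricts to the pieces of any sphere system, without changing parities. Let
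\[
\Eu^\gamma_{g,S}\subset \X_{g,S}
\]
be the subcomplex spanned by the marked graphs in which all edges are odd. If all hairs are odd, every vertex of such a graph has even valence.

\subsection{Forgetting a hair}
The next lemma is a chain-level form of a familiar argument, cf.\ \cite{HV}.

\begin{lemma}\label{lem:forget}
Let $(g,S)$ be stable and let $z\notin S$.
\begin{enumerate}
\item If $S=\emptyset$, then $\X_{g,\{z\}}$ and $\X_{g,\emptyset}$ are quasi-isomorphic.
\item Suppose that $z$ is even for $\gamma$, so that $\gamma$ is also a class for the type $(g,S)$, and that some hair in $S$ is odd. If $\Eu^\gamma_{g,S}\geq a$, then $\Eu^\gamma_{g,S\cup\{z\}}\geq a+1$.
\end{enumerate}
\end{lemma}
\begin{proof}
A marked stable graph of type $(g,S\cup\{z\})$ is the same as a marked stable graph $\Gamma$ of type $(g,S)$ together with a vertex, edge or hair of the universal cover of $\Gamma$, at which $z$ is attached. Attaching $z$ to an edge or a hair subdivides it and raises the degree by one. The marking identifies the lifts of the hairs with a set independent of $\Gamma$.

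Let $\X'\subset\X_{g,S\cup\{z\}}$ be the subcomplex in which $z$ is attached to a vertex or an edge. Define a chain map $\pi\colon \X'\to\X_{g,S}$ by forgetting $z$ in the first case and by zero in the second. Filter both sides by the number of edges of $\Gamma$. On the graded piece belonging to $\Gamma$, the map $\pi$ is the augmentation of the cellular chain complex of a tree, namely of the universal cover without its hairs. So $\pi$ is a quasi-isomorphism. This proves (1), where $\X'$ is everything.

For (2), all edges of the larger graph are odd exactly when all edges of $\Gamma$ are odd and $z$ is not attached to an even hair. Put $\Eu'=\X'\cap\Eu^\gamma_{g,S\cup\{z\}}$. As before, $\pi\colon\Eu'\to\Eu^\gamma_{g,S}$ is a quasi-isomorphism, and there is an exact sequence
\[
0\to \Eu'\to \Eu^\gamma_{g,S\cup\{z\}}\to\bigoplus \Sigma\,\Eu^\gamma_{g,S}\to 0,
\]
with one summand for each lift of an odd hair. The connecting map contracts the new edge, so its composite with $\pi$ is $\pm\mathrm{id}$ on each summand. There is at least one summand, hence the connecting map is onto in every degree. Thus $H_j(\Eu^\gamma_{g,S\cup\{z\}})$ embeds in $\bigoplus H_{j-1}(\Eu^\gamma_{g,S})$.
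\end{proof}

\section{The spectral sequence: deleting a vertex}\label{sec:vertex}
Let $g\geq 1$ and fix a hair $x\in S$. The vertex carrying $x$ is the \emph{root}. Remove the root and the hair $x$ from a graph, as a topological space, and call the connected components of the remainder the \emph{branches}. Thus a tadpole or a further hair at the root is a branch by itself.

Contracting an edge cannot decrease the number of branches. Hence the graphs with at least two branches span a subcomplex $\mathsf{C}\subset\X_{g,S}$. The quotient $\X_{g,S}/\mathsf C$ is a marked, homological version of the hairy complex with deformed differential of \cite{KWZ}, in which at least two hairs come from the root. To compare it with $\X_{g,S}$ we use the cut vertex argument of \cite{CGV}; see also \cite{Br}.

\begin{lemma}\label{lem:cut}
The complex $\mathsf C$ is acyclic.
\end{lemma}
\begin{proof}
Let $\bar\Gamma$ be obtained from $\Gamma$ by contracting all separating edges. If $\Gamma$ has a single branch, then no edge at the root is separating, and $\bar\Gamma$ has a single branch too. So $\Gamma$ lies in $\mathsf C$ if and only if $\bar\Gamma$ does.

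Filter $\mathsf C$ by the number of non-separating edges. The associated graded complex is a direct sum over the marked graphs $\bar\Gamma$ with at least two branches and no separating edge. Up to a shift, the summand of $\bar\Gamma$ is the augmented chain complex of the simplicial complex $L$ of systems of separating spheres that can be added to $\bar\Gamma$. By (S2) and (S3), such a sphere is a partition of the half-edges at one vertex. If that vertex is the root, the partition does not divide the half-edges of any branch.

As $g\geq1$, some branch $B$ of $\bar\Gamma$ is not a hair. It has at least two half-edges at the root, because no edge is separating. There are at least two other half-edges at the root, namely $x$ and one from another branch. So the partition into the half-edges of $B$ and the rest is a vertex of $L$. It is nested with every other separating partition at the root, and it is disjoint from all spheres at other vertices. Hence $L$ is a cone.
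\end{proof}

\begin{prop}\label{prop:vanish}
If $g\geq 1$ and $s=|S|\geq 1$, then $\X_{g,S}\geq 2g-2+s$. If $g\geq 2$, then $\X_{g,\emptyset}\geq 2g-1$.
\end{prop}
\begin{proof}
The second statement follows from the first by Lemma \ref{lem:forget}(1). We prove the first by induction on $g$. For $(g,s)=(1,1)$ there is nothing in degree zero, so we may exclude this case. By Lemma \ref{lem:cut} it suffices to treat $\X_{g,S}/\mathsf C$.

In a graph with one branch, the root carries $x$ and $h\geq 2$ edges, none of them a tadpole. Deleting the root leaves a stable graph of loop order $g-h+1$ with $s-1+h$ hairs. Contracting an edge at the root increases $h$, while the other contractions preserve it. So we may filter by $h$. By (S2), the graded piece is a direct sum of complexes
\[
\Sigma^h\,\X_{g-h+1,S'},\qquad |S'|=s-1+h,
\]
one for each possible system of $h$ spheres around the root. If $h\leq g$, then by induction such a complex is
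\[
\geq h+2(g-h+1)-2+(s-1+h)=2g-1+s.
\]
If $h=g+1$, then by \eqref{equ:trees} it is $\geq (g+1)+(s+g)-3=2g-2+s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sphere}]
By (S1) and (S4), $\X_{g,\emptyset}$ is the simplicial chain complex of the pair $(\FS_g,\partial\FS_g)$, with degrees raised by one. Since $\FS_g$ is contractible,
\[
\widetilde H_i(\partial\FS_g;\Z)\cong H_{i+2}(\X_{g,\emptyset}),
\]
and this vanishes for $i<2g-3$. By the results of \cite{BG} quoted in the introduction, $\partial\FS_g$ is homotopy equivalent to a complex of dimension $2g-3$, which is connected, and simply connected if $g\geq3$. The Hurewicz and Whitehead theorems finish the proof.
\end{proof}

\subsection{Remark: Graph homology as group homology}
Put $\St_g=\widetilde H_{2g-3}(\partial\FS_g;\K)$. The complex of projective modules $\K\otimes\X_{g,\emptyset}$ has homology $\St_g$, concentrated in degree $2g-1$. This gives the following.

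\begin{cor}
For $g\geq2$ and every representation $V$ of $\Out(F_g)$,
\[
H_j(\G_{g,\emptyset}(V))\cong H_{j-2g+1}(\Out(F_g);\St_g\otimes V).
\]
\end{cor}

\section{The spectral sequence: deleting an Eulerian subgraph}\label{sec:euler}
A 4-valent graph of loop order $g$ with $s$ hairs has $2g-2+s/2$ edges. We now show that Eulerian graphs with hairs have no homology in lower degree. The induction forces us to allow even hairs as well. For trees without even hairs, the statement is closely related to the results of Hanlon and Wachs on Lie $k$-algebras \cite{HW}.

\begin{prop}\label{prop:euler}
Let $(g,S)$ be stable, and suppose that $\gamma$ has $s>0$ odd hairs and $t$ even hairs. Then
\[
\Eu^\gamma_{g,S}\geq 2g-2+\frac s2+t.
\]
\end{prop}
\begin{proof}
We use induction on $3g-3+|S|$. If this number is zero, then $(g,s,t)=(0,2,1)$ and the claim is empty. If it is positive and $t>0$, we remove an even hair and apply Lemma \ref{lem:forget}(2). So assume $t=0$, and put $a=2g-2+s/2$. Since $s\geq2$, Proposition \ref{prop:vanish} and \eqref{equ:trees} give $\X_{g,S}\geq a$. It therefore suffices to show that
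\begin{equation}\label{equ:quot}
\X_{g,S}/\Eu^\gamma_{g,S}\geq a+1.
\end{equation}

\emph{The filtration.} For a marked stable graph $\Gamma$, let $W(\Gamma)$ be the set of vertices that are joined to a hair by a possibly empty path of odd edges. Let $\rho(\Gamma)$ be the system of spheres dual to the even edges with an endpoint in $W(\Gamma)$. Put
\[
c(\Gamma)=\sum_{v\notin W(\Gamma)}(\val(v)-2).
\]
An edge outside $\rho(\Gamma)$ has either both or none of its endpoints in $W(\Gamma)$, and contracting it changes neither $\rho$ nor $c$. Contracting an edge of $\rho(\Gamma)$ with both endpoints in $W(\Gamma)$ preserves $c$ and lowers $|\rho|$. Contracting any other edge of $\rho(\Gamma)$ lowers $c$. Hence the lexicographic order on the pairs $(c,|\rho|)$ defines a finite filtration of $\X_{g,S}$. Its lowest term, where $\rho=\emptyset$, is $\Eu^\gamma_{g,S}$.

\emph{The first page.} The associated graded complex is a direct sum over the systems $\rho$. Call a piece of $\rho$ \emph{outer} if it contains a boundary sphere of $M_{g,S}$, and \emph{inner} otherwise. If $\rho=\rho(\Gamma)$, then the vertices in the outer pieces are exactly those of $W(\Gamma)$, all edges within outer pieces are odd, and every sphere of $\rho$ has an outer piece on at least one side. Conversely, fix such a $\rho$. Choose any simple system of odd spheres in each outer piece and any simple system in each inner piece. The resulting graph $\Gamma$ has $\rho(\Gamma)=\rho$. By (S2) the summand of $\rho$ is therefore
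\begin{equation}\label{equ:summand}
\Sigma^{e}\bigotimes_{P\text{ outer}}\Eu^{\gamma|_P}_{g_P,S_P}\otimes\bigotimes_{P\text{ inner}}\X_{g_P,S_P},\qquad e=|\rho|,
\end{equation}
where $(g_P,S_P)$ is the type of $P$.

\emph{The estimate.} Let $e\geq1$. The piece $P$ has $s_P$ odd boundary spheres, coming from $S$, and $t_P$ even ones, coming from $\rho$. We have $\sum s_P=s$, $\sum t_P=2e$ and $\sum(g_P-1)=g-1-e$.

Each piece has a smaller value of $3g-3+|S|$ than $M_{g,S}$. So by induction the factor of an outer piece is $\geq 2g_P-2+s_P/2+t_P$. For an inner piece $s_P=0$. Its factor obeys the same bound if $g_P\geq1$, by Proposition \ref{prop:vanish}, and that bound minus one if $g_P=0$, by \eqref{equ:trees}. Let $r$ be the number of inner pieces with $g_P=0$. Then \eqref{equ:summand} is
\[
\geq e+2(g-1-e)+\frac s2+2e-r=a+e-r.
\]
Each of these $r$ pieces has at least three boundary spheres, and no sphere of $\rho$ has inner pieces on both sides. Hence $e\geq 3r$, and so $e-r\geq 1$. This proves \eqref{equ:quot}.
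\end{proof}

\section{The spectral sequence: counting odd vertices}\label{sec:odd}
Fix a stable type $(g,S)$ and a module $V$, and write $s=|S|$ and $\G=\G_{g,S}(V)$. For a stable graph, let $k$ be the number of vertices of odd valence, and put
\[
q=\sum_v\left\lfloor\frac{\val(v)-3}{2}\right\rfloor,\qquad a_k=2g-2+\frac{s+k}{2}.
\]
From $\sum_v(\val(v)-2)=2g-2+s$ it follows that the graph has $a_k-q$ edges. It is low-valent if and only if $q=0$.

The operator $\partial_0$ changes $(k,q)$ by $(0,1)$, and $\partial_1$ changes it by $(-2,0)$. So $\G$ is a bicomplex. The first page of the spectral sequence for the filtration by $k$ is $E^1_{k,q}=H(\G,\partial_0)$, with differential induced by $\partial_1$. A low-valent element $x$ has a low-valent boundary exactly when $\partial_0x=0$. Hence the row $E^1_{\bullet,0}$ is the complex $\Low$.

\begin{prop}\label{prop:rows}
Let $q\geq1$.
\begin{enumerate}
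\item If $S\neq\emptyset$, then $E^1_{\bullet,q}=0$.
\item If $S=\emptyset$, then the complex $(E^1_{\bullet,q},\partial_1)$ is acyclic.
\end{enumerate}
\end{prop}

Theorem \ref{thm:main} follows at once. Its first part is (1). In both cases the filtered map $\Low\to\G$ is an isomorphism on second pages, and the filtrations are finite, which gives the second part. It remains to prove the proposition.

\subsection{A resolution by Eulerian graphs}
We want to place an extra hair at each odd vertex. Proposition \ref{prop:euler} allows hairs to meet at a vertex, so we resolve the condition that these hairs stay apart. Consider the graded commutative algebra
\[
R=\K[u]\otimes\Lambda[\zeta],
\]
where $u$ has degree 0 and weight 1, and $\zeta$ has degree 1 and weight 2.

A \emph{decorated graph} is a graph of type $(g,S)$, not necessarily stable, with a monomial of $R$ at each vertex. We require that at each vertex the valence plus the weight be even and at least 4. Decorated graphs with coefficients in $\ori(\Gamma)\otimes V(\Gamma)$, modulo isomorphisms, span a graded vector space $\mathsf{R}$. The degree is the number of edges plus the number of factors $\zeta$. Let $\mathsf R_k$ be the part of total weight $k$; it involves finitely many graphs.

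The differential $D_0$ on $\mathsf R_k$ is the sum of two terms. One contracts edges and multiplies the decorations. The other applies to the decorations the derivation with $\zeta\mapsto u^2$ and $u\mapsto0$. The decorated graphs whose underlying graph is stable span a subcomplex $\mathsf R^{\mathrm{st}}_k$.

Let $\G_k\subset \G$ be spanned by the graphs with $k$ odd vertices. Setting $u^2=\zeta=0$ and then erasing the remaining factors $u$ gives a chain map $p\colon(\mathsf R^{\mathrm{st}}_k,D_0)\to(\G_k,\partial_0)$.

\begin{lemma}\label{lem:res}
Both maps $\mathsf R_k\hookleftarrow\mathsf R_k^{\mathrm{st}}\xrightarrow{p}\G_k$ are quasi-isomorphisms.
\end{lemma}
\begin{proof}
Filter by the number of edges, so that only the term $\zeta\mapsto u^2$ remains. Before taking coinvariants under its finite automorphism group, each graph contributes a tensor product of complexes of allowed decorations, one for each vertex. The homology of $R$ is spanned by $1$ and $u$. So at a vertex of valence at least 3 the homology is spanned by $1$ or by $u$, according to parity. At a vertex of valence 1 or 2 only weights $\geq 2$ are allowed, and the homology is zero.
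\end{proof}

Let $\mathsf U_k=\mathsf R_k$ if $S\neq\emptyset$. If $S=\emptyset$, let $\mathsf U_k\subset\mathsf R_k$ be the subcomplex spanned by the decorated graphs containing at least one factor $u$.

\begin{lemma}\label{lem:U}
We have $\mathsf U_k\geq a_k$.
\end{lemma}
\begin{proof}
Filter by the number $t$ of factors $\zeta$, so that only edge contraction remains. Replace the factors $u$ by hairs labelled by a set $I$ of size $k-2t$, and the factors $\zeta$ by hairs labelled by a set $J$ of size $t$. Put $S^+=S\sqcup I\sqcup J$. By the definition of $\mathsf U_k$, the set $S\sqcup I$ is not empty.

The condition on decorations now says that the graph of type $(g,S^+)$ is stable, and that each vertex has an even number of half-edges not in $J$. In other words, the sum of all edges and all hairs in $S\sqcup I$ is a relative mod 2 cycle. The marked graphs with this property span the complex
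\[
\Eu=\bigoplus_\gamma\Eu^\gamma_{g,S^+},
\]
where $\gamma$ runs over the classes whose set of odd hairs is $S\sqcup I$. Regard $V$ as an $\A_{g,S^+}$-module by forgetting the new hairs. The graded piece of $\mathsf U_k$ is then obtained from $\Sigma^t\,\Eu\otimes_{\A_{g,S^+}}V$ by symmetrizing over $I$ and antisymmetrizing over $J$.

Proposition \ref{prop:euler} gives
\[
\Eu\geq 2g-2+\frac{s+k-2t}{2}+t=a_k.
\]
This bound survives tensoring with $V$, by projectivity, and it survives taking coinvariants under finite groups.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rows}(1)]
By Lemmas \ref{lem:res} and \ref{lem:U} we have $(\G_k,\partial_0)\geq a_k$, while $E^1_{k,q}$ lies in degree $a_k-q$.
\end{proof}

\subsection{Graphs without hairs}
Now let $S=\emptyset$, so that $g\geq2$. We first lift $\partial_1$ to the resolution. Let $D_1$ be the operator on $\mathsf R^{\mathrm{st}}=\bigoplus_k\mathsf R_k^{\mathrm{st}}$ induced by the derivation with $\zeta\mapsto-1$ and $u\mapsto0$. It lowers the weight by 2, and $D_0+D_1$ is a differential.

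The substitution $u\mapsto1$, $\zeta\mapsto0$ kills $u^2-1$, so it defines a chain map
\[
(\mathsf R^{\mathrm{st}},D_0+D_1)\to(\G,\partial).
\]
Each odd vertex carries a factor $u$. Hence this map respects the increasing filtrations by $k$, and its associated graded map is $p$. Together with Lemma \ref{lem:res} we obtain an isomorphism of first pages,
\begin{equation}\label{equ:E1}
\big(H(\mathsf R^{\mathrm{st}},D_0),D_1\big)\cong(E^1,\partial_1).
\end{equation}

Next consider the quotients $\mathsf Q_k=\mathsf R_k/\mathsf U_k$ and their sum $\mathsf Q$. It is spanned by graphs with only even valences, in which some vertices carry a factor $\zeta$, among them all bivalent ones. The differential $D_0$ on $\mathsf Q$ is edge contraction.

\begin{lemma}\label{lem:homotopy}
There are operators $D_1$ and $\eta$ on $\mathsf Q$, changing (weight, degree) by $(-2,-1)$ and $(2,1)$ respectively, with the following properties.
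\begin{enumerate}
\item Both anticommute with $D_0$.
\item The map $\mathsf R^{\mathrm{st}}\to\mathsf Q$ commutes with $D_1$.
\item $D_1\eta+\eta D_1=-(2g-2)\,\mathrm{id}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Define $\widehat{\mathsf Q}$ like $\mathsf Q$, but allow undecorated bivalent vertices. On $\widehat{\mathsf Q}$, let $D_1$ be induced by the derivation $\zeta\mapsto-1$. Let $\eta$ be multiplication by
\[
\sum_v(\val(v)-2)\,\zeta_v,
\]
where $\zeta_v$ denotes $\zeta$ placed at the vertex $v$. These are the coefficients used for the transfer in \cite{CHKV}. The operator $D_1$ anticommutes with edge contraction because it is a derivation. So does $\eta$, because $\val(v)-2$ is additive when an edge is contracted. The identity (3) holds since $\sum_v(\val(v)-2)=2g-2$.

Let $\mathsf N\subset\widehat{\mathsf Q}$ be spanned by the graphs with an undecorated bivalent vertex $w$. It is preserved by $D_1$, and also by $\eta$, which has coefficient zero at $w$. The two edges at $w$ are distinct as $g\geq2$. Contracting one or the other gives the same marked decorated graph with opposite orientations, and all other contractions keep $w$. So $\mathsf N$ is also preserved by edge contraction. Therefore all three operators descend to $\widehat{\mathsf Q}/\mathsf N=\mathsf Q$. Property (2) is immediate, since stable graphs have no bivalent vertices.
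\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rows}(2)]
Let $q\geq1$. By Lemma \ref{lem:U}, the homology of $\mathsf U_k$ vanishes in degrees $a_k-q$ and $a_k-q-1$. With Lemma \ref{lem:res} this gives isomorphisms
\[
H_{a_k-q}(\mathsf R^{\mathrm{st}}_k,D_0)\cong H_{a_k-q}(\mathsf R_k,D_0)\cong H_{a_k-q}(\mathsf Q_k,D_0).
\]
By \eqref{equ:E1} and Lemma \ref{lem:homotopy}(2), they identify the row $(E^1_{\bullet,q},\partial_1)$ with
\[
\Big(\bigoplus_kH_{a_k-q}(\mathsf Q_k,D_0),\,D_1\Big).
\]
Since $a_{k+2}=a_k+1$, the operator $\eta$ acts on this complex. By Lemma \ref{lem:homotopy}(3), $-\eta/(2g-2)$ is a contracting homotopy.
\end{proof}

\end{document}
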